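\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assume}{Assumption}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sP}{\mathsf P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\Ch}{Ch}

\begin{document}

\title{Sharpness of the topological Anderson transition\\ for Dirac operators with random mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
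\maketitle

\begin{abstract}
When disorder drives a two-dimensional insulator from one topological phase to another, localization must fail along the way. Topology does not decide whether it fails at a single point or on a whole metallic interval.

This paper settles the question for the regularized Dirac operator on the honeycomb lattice with an i.i.d.\ random mass. The disorder need not be weak: the only restriction on its size is an explicit lower bound on the local mass. We prove that there is a single critical mass. At every other value the Fermi level lies in a mobility gap, with Chern number $0$ on one side and $\pm1$ on the other. At the critical value, dynamical localization fails. For on-site disorder, the critical mass increases strictly with the disorder strength, so that a trivial insulator becomes a topological Anderson insulator through exactly one transition.

The proofs combine random-cluster bounds on the zero-energy Green function, a sharp threshold argument in a random environment, and a finite-volume localization criterion for non-monotone potentials.
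\end{abstract}

\noindent{\bf AMS:} 47B80, 60K35, 81Q10, 81V70, 82B44.

\section{Introduction}

Adding disorder to a trivial insulator can turn it into a Chern insulator. This effect, called the topological Anderson insulator, was found numerically in \cite{LCJS} and attributed in \cite{Groth} to a renormalization of the mass in a random Dirac equation. Bal and Dang \cite{BD} justified the mechanism for periodic fluctuations, and showed that the bulk gap closes at some intermediate value of the parameter. Bal \cite{Bal} then constructed the interface index for random fluctuations whose rare regions fill the gap, without addressing localization.

This paper is about the transition itself. Rigorous results on disordered Chern insulators prove localization in perturbative regimes. They then deduce from a jump of the Chern number that there is \emph{at least one} delocalized point in between. See \cite{BES,AG,GKS} and, for transitions in the disorder strength, \cite{PRR}. The expected phase diagram says much more: a single critical line should separate the two localized phases. The known arguments exclude neither a metallic region nor a succession of transitions.

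For a Dirac operator with random mass \cite{LFSG}, the distinction is a real one. This model belongs to symmetry class D, in which a metallic phase is predicted and is seen numerically at strong disorder \cite{SF,CRK,MTB}. Its absence in other regimes has been argued on physical and numerical grounds \cite{RL,BMT}.

We prove that the transition is sharp for the honeycomb discretization \eqref{eq:H} of the regularized Dirac operator with mass fluctuations. Exponential dynamical localization near the Fermi level holds \emph{all the way up to a single critical mass}, from both sides, and it fails at that mass (Theorem~\ref{thm:sharp}). For on-site disorder, we bound the critical mass explicitly and show that it is strictly increasing in the disorder strength (Theorem~\ref{thm:TAI}). To our knowledge, this is the first proof that a plateau transition of a two-dimensional Hamiltonian with i.i.d.\ disorder takes place at a single point. The closest precedent is a class C network model, in which certain averages reduce to percolation \cite{GLR}.

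\medskip

The link between class D and disordered Ising models is classical \cite{CF,RL}. Wolff \cite{Wolff} matched the partition function of our operator, at constant mass, with that of the honeycomb Ising model. Our path expansion is a form of the inverse Kac--Ward formula \cite{Lis,CCK}. Critical interfaces of the weakly disordered Ising model were recently studied in \cite{OAI}; that work is not used here.

Our threshold argument follows the strategy of \cite{BR,BDC} and borrows ideas from \cite{GG,DRT,GP}. The disorder average has no domain Markov property, so these works do not apply directly, and we give the argument in full. The Ising representation is available only at zero energy, and the random potential has no sign. To reach an interval of energies, we combine the finite-volume method of \cite{ASFH} with a reverse H\"older inequality, a tool used at large disorder in \cite{ESS}.

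The method has limits. It uses the honeycomb lattice and the lower bound on the mass in Assumption~\ref{as:adm}. It does not give uniqueness of the transition for a random electric potential, and we do not determine any critical exponent.

\medskip

Section~\ref{sec:form} introduces the model, states three intermediate results, and then gives the two main theorems. Section~\ref{sec:proofs} contains the proofs.

\section{Formulation and main results}\label{sec:form}

\subsection{Dirac model with random mass}

We fix an integer $K\ge1$, the correlation length of the disorder. On-site disorder corresponds to $K=1$. The notation is as follows.
\begin{itemize}
\item $\HH$ is the honeycomb lattice with edges of length one and a face centered at the origin. Adjacency is written $x\sim y$.
\item $\cL$ is $K$ times the lattice of face centers. Two shortest vectors of $\cL$ at angle $\pi/3$ define coordinates $(\xi_1,\xi_2)$. We set $\xi_3=-\xi_1-\xi_2$ and $|x|=\max(|\xi_1(x)|,|\xi_2(x)|)$.
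\item The lines $\xi_j\in\mathbb Z$ cut the plane into triangles, called \emph{blocks}, with $K^2$ vertices each. Translations by $\cL$ and permutations of $\xi_1,\xi_2,\xi_3$ preserve $\HH$, its dual lattice, and the family of blocks.
\item $\Lambda_L$ is the set of vertices with $(\xi_1,\xi_2)\in[-L,L+1]^2$, and $\Lambda_L(x)$ is its $\cL$-translate whose central cell contains $x$. For $S\subset\HH$, the set $\partial S$ consists of both endpoints of all edges that leave $S$.
\item For an operator $A$ on $\ell^2(\HH;\mathbb C^2)$, $A(x,y)$ is its $2\times2$ matrix kernel. The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$, and $\sigma=(\sigma_1,\sigma_2)$.
\item Constants $c,C>0$ may change from line to line and may depend on $K$.
\end{itemize}

The Hamiltonian is the bounded self-adjoint operator
\begin{equation}\label{eq:H}
(H\psi)(x)=-\frac i2\sum_{y\sim x}\big((y-x)\cdot\sigma\big)\psi(y)
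+\sigma_3\Big((m+\lambda V_x)\psi(x)-\frac12\sum_{y\sim x}\big(\psi(y)-\psi(x)\big)\Big).
\end{equation}
It satisfies $\sigma_1\overline H\sigma_1=-H$, and we place the Fermi level at $0$. We write $G(z)=(H-z)^{-1}$. For $D\subset\HH$, $H_D$ is the compression of $H$ to $D$, and $G_D(z)=(H_D-z)^{-1}$ is extended by zero outside $D$. We abbreviate $G_D=G_D(0)$.

\begin{assume}[Disorder]\label{as:dis}
The field $V$ is constant on each block $b$. The values $V_b$ are i.i.d., with mean zero and a bounded density supported in $[-1,v_+]$ for some $v_+<\infty$.
\end{assume}

\begin{assume}[Admissible parameters]\label{as:adm}
We have $\lambda\ge0$ and $m-\lambda>-m_*$, where $m_*=\frac{3-\sqrt3}2\approx0.634$.
\end{assume}

\begin{remark}
Give the edges length $h$ and multiply $H$ by $4/(3h)$. The result is a finite-difference version of
\[
-i\nabla\cdot\sigma+(M(x)+\beta\Delta)\sigma_3,\qquad \beta=-\tfrac h2,\qquad M=\tfrac4{3h}(m+\lambda V).
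\]
This is the operator of \cite{BD} with fluctuations in the mass only. Assumption~\ref{as:adm} bounds $M$ from below by $-4m_*/(3h)$. Hence a bounded mass of \emph{any} strength, i.i.d.\ on unit triangles, is admissible once the mesh $h=1/(\sqrt3K)$ is fine enough. We make no claim about the limit $h\to0$.
\end{remark}

\subsection{Random-cluster representation}

Define
\[
\varphi_x=\tfrac32+m+\lambda V_x,\qquad a_x=\Big(\frac{\sqrt3}{2\varphi_x}\Big)^{1/2},\qquad t_{xy}=a_xa_y\quad(x\sim y).
\]
The operator $H$ depends only on the field $\varphi$. Assumption~\ref{as:adm} keeps $\varphi$ in a compact subset of $(\sqrt3/2,\infty)$, so that $t_e<1$.

For a set of edges $\zeta$, let $t^\zeta=\prod_{e\in\zeta}t_e$, and let $\odd(\zeta)$ be its set of vertices of odd degree. On a finite graph $D$ with $t_e\le1$, put
\[
Z(D)=\sum_{\odd(\zeta)=\emptyset}t^\zeta,\qquad
\sP_D(\omega)=\frac{2^{k(\omega)-|D|}}{Z(D)}\prod_{e\in\omega}2t_e\prod_{e\notin\omega}(1-t_e).
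\]
Here $\omega$ is the set of \emph{open} edges, $k(\omega)$ is its number of connected components, and $|D|$ is the number of vertices. This is the random-cluster measure of the Ising model. We write $\sP_D(f)$ for expectations and $x\leftrightarrow y$ for connection by open edges.

We use the following standard facts \cite[Chapters 2 and 3]{Gri}.
\begin{itemize}
\item The measure is positively associated (FKG), also after conditioning on the state of some edges, and it increases with that conditioning.
\item It increases with the $t_e$, hence decreases with $\varphi$. Its marginal on a subgraph lies between the free and the wired measures of that subgraph.
\item If the $t_e$ stay in a compact subset of $(0,1)$, so do the conditional probabilities of single edges (finite energy).
\end{itemize}

A \emph{circuit} is a simple cycle. It \emph{separates} two points if it avoids both and surrounds exactly one.

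\begin{lemma}\label{lem:green}
Let $D\subset\HH$ be finite, with $\varphi\ge\sqrt3/2$ on $D$. Then $H_D$ is invertible, and for $x,y\in D$,
\begin{equation}\label{eq:primal}
\norm{G_D(x,y)}\le\tfrac43\,\sP_D(x\leftrightarrow y)\le\tfrac43 .
\end{equation}
If $x$ and $y$ are distinct and not adjacent, and $t_e<1$ for the edges $e$ at $x$ or $y$, then
\begin{equation}\label{eq:dual}
\norm{G_D(x,y)}\le 12\prod_{e\ni x\text{ or }y}(1-t_e)^{-1}\ \sP_D(\text{no open circuit separates $x$ from $y$}).
\end{equation}
\end{lemma}

The first bound will control the trivial phase, and the second the topological phase.

\subsection{Resolvent estimates}

Let the $\varphi_b$ be i.i.d.\ with a law $\mu$ of compact support in $(\sqrt3/2,\infty)$. Point masses are allowed. Set
\[
\tau_L=\max_{x\in\Lambda_0}\sum_{u\in\partial\Lambda_L}\EE\norm{G_{\Lambda_L}(x,u)},\qquad
\pi_L=\max_{x\in\Lambda_0}\sum_{u\in\partial\Lambda_L\cap\Lambda_L}\EE\,\sP_{\Lambda_L}(x\leftrightarrow u).
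\]
We call $\mu$ \emph{subcritical} if $\liminf_L L^2\pi_L=0$. This property is preserved when $\mu$ increases stochastically. By \eqref{eq:primal}, it implies $\liminf_LL^2\tau_L=0$.

\begin{proposition}[Dichotomy]\label{prop:dich}
For every such $\mu$ and every $\theta>0$, either $\liminf_LL^2\tau_L=0$ for the law $\mu$, or the law of $\varphi_b+\theta$ is subcritical.
\end{proposition}

We say that $H$ has a \emph{mobility gap} if there are $E_0,c,C>0$ and $s\in(0,1)$ such that, for all $x,y$,
\begin{align}
\sup_{|E|\le 2E_0,\ \eta\ne0}\EE\norm{G(E+i\eta;x,y)}^s&\le Ce^{-c|x-y|},\label{eq:AM}\\
\EE\sup_f\norm{f(H)(x,y)}&\le Ce^{-c|x-y|}.\label{eq:DL}
\end{align}
The last supremum is over Borel functions $|f|\le1$ supported in $[-E_0,E_0]$. The bound \eqref{eq:DL} is exponential dynamical localization. It implies that the spectrum in this interval is almost surely pure point \cite{AW}.

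\begin{proposition}[Finite-volume criterion]\label{prop:crit}
There is $c_0=c_0(K)>0$ with the following property. Let $(m,\lambda)$ be admissible with $\lambda>0$, and suppose that $L^2\tau_L<c_0$ for one $L\ge1$. Then $H$ has a mobility gap, with constants that are uniform in a neighborhood of $(m,\lambda)$.
\end{proposition}

\subsection{Topological classification}

Let $P=\mathbf 1_{(-\infty,0)}(H)$, and let $X_j$ be multiplication by $\lfloor\xi_j\rfloor$. The Chern number is
\[
\Ch=2\pi i\sum_{x\in\Lambda_0}\EE\tr\big(P[[X_1,P],[X_2,P]]\big)(x,x).
\]
It is a well-defined integer whenever $\EE\norm{P(x,y)}$ decays exponentially \cite{BES,AG}. This is the case in a mobility gap.

Our main result is the following.

\begin{theorem}[Sharp transition]\label{thm:sharp}
Let $K\ge1$ and let Assumption~\ref{as:dis} hold. For every $\lambda>0$ there is $m_c(\lambda)\in[-v_+\lambda,\lambda]$ such that, for all admissible $m$:
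\begin{enumerate}[label=\rm(\roman*)]
\item If $m>m_c(\lambda)$, then $H$ has a mobility gap and $\Ch=0$.
\item If $m<m_c(\lambda)$, then $H$ has a mobility gap and $|\Ch|=1$.
\item If $m=m_c(\lambda)$, then $\tau_L\ge c_0L^{-2}$ for all $L\ge1$. Moreover, for every $g\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$,
\[
\sup_{t>0}\ \sum_{x\in\Lambda_0}\sum_{y\in\HH}|y|^{24}\,\EE\norm{(e^{-itH}g(H))(x,y)}^2=\infty .
\]
In particular, $H$ has no mobility gap.
\end{enumerate}
\end{theorem}

All three cases occur as soon as $m_c(\lambda)$ is admissible, which holds when $(1+v_+)\lambda<m_*$. For on-site disorder, $\lambda<m_*$ is enough, and we can locate the transition. Let $s_*=3\sqrt3/2$. For $0<\lambda<m_*$, define $m^\pm(\lambda)\in(0,\lambda)$ by
\[
\EE\frac1{\frac32+m^++\lambda V_x}=\frac23,\qquad
\EE\frac1{\frac32+s_*+m^-+\lambda V_x}=\frac1{\frac32+s_*}.
\]

\begin{theorem}[Disorder-induced transition]\label{thm:TAI}
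Let $K=1$ and let Assumption~\ref{as:dis} hold. On $(0,m_*)$, the function $m_c$ is strictly increasing and $1$-Lipschitz, and
\[
0<m^-(\lambda)\le m_c(\lambda)\le m^+(\lambda)<\lambda .
\]
Consequently, for every $m$ with $0<m<\sup_{\lambda<m_*}m_c(\lambda)$, there is exactly one critical disorder strength $\lambda_c\in(0,m_*)$. The operator has a mobility gap with $\Ch=0$ for $0\le\lambda<\lambda_c$. It is delocalized in the sense of Theorem~\ref{thm:sharp}{\rm(iii)} at $\lambda_c$. It has a mobility gap with $|\Ch|=1$ for $\lambda_c<\lambda<m_*$.
\end{theorem}

\begin{example}[Uniform on-site disorder]
Let $K=1$ and let $V_x$ be uniform on $[-1,1]$. With $c_*=\frac32(1+\sqrt3)$, the bounds read
\[
\lambda\coth(\lambda/c_*)-c_*\ \le\ m_c(\lambda)\ \le\ \lambda\coth(2\lambda/3)-\tfrac32 .
\]
For instance, $0.029<m_c(0.6)<0.080$. When $|m|\le\lambda$, there are arbitrarily large regions of nearly vanishing mass, so that $0$ belongs to the almost sure spectrum. On both sides of the transition, the mobility gap is therefore not a spectral gap.
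\end{example}

\begin{remark}
The proof of \eqref{eq:AM} is unchanged if a sufficiently small on-site Hermitian potential, independent of $V$, is added to $H$. The smallness required is uniform on compact sets of admissible masses $m\neq m_c$. With a weak electric potential, the set of masses at which \eqref{eq:AM} may fail thus shrinks to $m_c$ as that potential tends to zero.
\end{remark}

\section{Proof of the localization and sharpness results}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:green}]
\begin{enumerate}[wide]
\item \emph{Spinor algebra.} For a unit vector $e=(\cos\vartheta,\sin\vartheta)$, let
\[
\chi_e=2^{-1/2}(1,-ie^{i\vartheta})^\top,\qquad \Pi_e=\chi_e\chi_e^*=\tfrac12(1+i\sigma_3\,e\cdot\sigma).
\]
Then
\begin{equation}\label{eq:wilson}
(\sigma_3H\psi)(x)=\varphi_x\psi(x)-\sum_{y\sim x}\Pi_{y-x}\psi(y).
\end{equation}
The matrix $\Pi_{-e}=1-\Pi_e$ is the adjugate of $\Pi_e$, and $\Pi_e\Pi_{-e}=0$. If $e'$ is $e$ turned by $\alpha\in(-\pi,\pi)$, then $\chi_e^*\chi_{e'}=\cos(\alpha/2)e^{i\alpha/2}$.

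For a self-avoiding path $\gamma$ with steps $e_1,\dots,e_n$, put $\Pi_\gamma=\Pi_{e_1}\cdots\Pi_{e_n}$, with $\Pi_\gamma=1$ if $n=0$. Every turn equals $\pm\pi/3$. Hence, for $n\ge1$,
\begin{equation}\label{eq:Pi}
\Pi_\gamma=(\sqrt3/2)^{n-1}e^{iW(\gamma)/2}\chi_{e_1}\chi_{e_n}^*,
\end{equation}
where $W(\gamma)$ is the total turning.

Let $\Gamma$ be a circuit through $x$. Going around $\Gamma$ from $x$ in the two directions gives two products $Q,Q'$ that are adjugates of one another. The total turning of a circuit is $\pm2\pi$, so that
\begin{equation}\label{eq:loop}
Q+Q'=(\tr Q)\,1=-(\sqrt3/2)^{|\Gamma|}\,1,\qquad\text{while}\qquad t^\Gamma=(\sqrt3/2)^{|\Gamma|}\prod_{v\in\Gamma}\varphi_v^{-1}.
\end{equation}

\item \emph{Path expansion.} Summing over self-avoiding paths in $D$, define
\begin{equation}\label{eq:path}
\cG(x,y)=\sum_{\gamma:x\to y}\Pi_\gamma\prod_{v\in\gamma}\varphi_v^{-1}\ \frac{Z(D\setminus\gamma)}{Z(D)} .
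\end{equation}
We claim that $\sigma_3H_D\cG=1$, so that $G_D=\cG\sigma_3$. Since all degrees are at most three, an edge set with no odd vertex is a union of disjoint circuits. For $x\in D'\subset D$, this gives
\begin{equation}\label{eq:Z}
Z(D')=Z(D'\setminus x)+\sum_{x\in\Gamma\subset D'}t^\Gamma Z(D'\setminus\Gamma).
\end{equation}

Expand $\sum_{x'\sim x}\Pi_{x'-x}\cG(x',y)$ over paths $\gamma'$ from $x'$ to $y$. Paths whose first step goes to $x$ contribute zero.

Suppose that $x\ne y$. If $\gamma'$ avoids $x$, apply \eqref{eq:Z} with $D'=D\setminus\gamma'$. The first term of \eqref{eq:Z} adds up to $\varphi_x\cG(x,y)$. The second gives a sum over pairs consisting of a circuit $\Gamma\ni x$ and a disjoint path from a neighbor of $x$ to $y$. If instead $\gamma'$ visits $x$, then the step $x\to x'$ followed by $\gamma'$ runs around a circuit and then leaves it along such a path. Each pair arises twice, once for each direction. By \eqref{eq:loop}, these terms cancel the previous sum. Thus $(\sigma_3H_D\cG)(x,y)=0$.

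For $x=y$, \eqref{eq:loop} shows that the expansion equals $-\sum_{\Gamma\ni x}t^\Gamma Z(D\setminus\Gamma)/Z(D)$. We also have $\varphi_x\cG(x,x)=Z(D\setminus x)/Z(D)$. The claim follows from \eqref{eq:Z}.

\item \emph{The first bound.} For a set $S$ of vertices and a function $F$, we have
\begin{equation}\label{eq:FK}
\sum_{\odd(\zeta)=S}t^\zeta F(\zeta)=Z(D)\,\sP_D(\bar F).
\end{equation}
Here $\bar F(\omega)$ is the average of $F$ over the sets $\zeta\subset\omega$ with $\odd(\zeta)=S$, and is zero if there are none. To see this, expand $1=\prod_{e\notin\zeta}(t_e+(1-t_e))$, and note that the number of such $\zeta\subset\omega$ is either $0$ or $2^{|\omega|+k(\omega)-|D|}$.

For $x\ne y$, \eqref{eq:Pi} gives $\norm{\Pi_\gamma}\prod_{v\in\gamma}\varphi_v^{-1}=\frac43a_xa_yt^\gamma$. Therefore
\[
\norm{\cG(x,y)}\le\frac4{3Z(D)}\sum_{\odd(\zeta)=\{x,y\}}t^\zeta=\frac43\,\sP_D(x\leftrightarrow y).
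\]
For $x=y$, use $\norm{\cG(x,x)}\le\varphi_x^{-1}\le\frac43$.

\item \emph{The second bound.} Fix the first step $x\to x'$ and the last step $y'\to y$; there are at most nine choices. Let $D'=D\setminus\{x,y\}$. A path with these steps, together with a family of circuits disjoint from it and from one another, is the same thing as an edge set $\zeta$ of $D'$ with $\odd(\zeta)=\{x'\}\triangle\{y'\}$. Call the path $\gamma_\zeta$. The corresponding part of \eqref{eq:path} has norm at most
\begin{equation}\label{eq:part}
\frac4{3Z(D)}\Big|\sum_\zeta t^\zeta e^{iW(\gamma_\zeta)/2}\Big| .
\end{equation}

The turning of a simple path $\gamma$ from $x$ to $y$ is
\[
W(\gamma)=\int_\gamma d\arg(z-x)+\int_\gamma d\arg(z-y).
\]
This is Hopf's argument: the direction of $\gamma(s')-\gamma(s)$ is continuous on the triangle $s<s'$, so its variation along the diagonal equals its variation along the other two sides.

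It follows that $(W(\gamma_\zeta)-W(\gamma_{\zeta'}))/2\pi$ is the sum of the winding numbers of $\gamma_\zeta-\gamma_{\zeta'}$ around $x$ and $y$. Its parity is that of the number of circuits of $\gamma_\zeta\triangle\gamma_{\zeta'}$ that separate $x$ from $y$. This parity is additive under symmetric differences. The circuits of $\zeta$ do not separate $x$ from $y$, because they avoid $\gamma_\zeta$, and likewise for $\zeta'$. Hence $e^{iW(\gamma_\zeta)/2}$ changes sign under $\zeta\mapsto\zeta\triangle\Gamma$ whenever the circuit $\Gamma$ separates $x$ from $y$.

Apply \eqref{eq:FK} on $D'$. The average $\bar F(\omega)$ vanishes when $\omega$ contains such a circuit, and has modulus at most one otherwise. Finally, for $\omega$ contained in $D'$,
\[
Z(D')\,\sP_{D'}(\omega)=Z(D)\,\sP_D(\omega)\prod_{e\ni x\text{ or }y}(1-t_e)^{-1}.
\]
Summing \eqref{eq:part} over the nine choices gives \eqref{eq:dual}.\qedhere
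\end{enumerate}
\end{proof}

Two elementary tools will be used in both propositions. The first compares domains. Let $S\subset D$ be finite and $\tilde G=G_S\oplus G_{D\setminus S}$. The resolvent identity and \eqref{eq:primal} give
\begin{equation}\label{eq:domain}
\norm{G_D(x,y)-\tilde G(x,y)}\le C\min\Big(\sum_{u\in\partial S}\norm{G_D(x,u)},\ \sum_{u\in\partial S}\norm{\tilde G(x,u)}\Big).
\end{equation}
By self-adjointness, the same bound holds with $y$ in place of $x$ on the right. The second tool is a tensorization property. We write $\norm F_p=(\EE|F|^p)^{1/p}$ and $\norm F_0=\exp\EE\log|F|$.

\begin{lemma}\label{lem:tensor}
Let $Y_1,\dots,Y_n$ be independent, $0\le p<q$, and $\delta\in\mathbb R$. Suppose that
\[
\norm{F(\dots,Y_j+\delta,\dots)}_q\le A\norm{F(\dots,Y_j,\dots)}_p
\]
for each $j$ and all fixed values of the other arguments. Then $\norm{F(Y_1+\delta,\dots,Y_n+\delta)}_q\le A^n\norm{F(Y)}_p$.
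\end{lemma}

\begin{proof}
By induction, apply the statement to $Y'=(Y_1,\dots,Y_{n-1})$. Then exchange the norms by
\[
\big\lVert\,\norm{\cdot}_{L^p(Y')}\big\rVert_{L^q(Y_n)}\le\big\lVert\,\norm{\cdot}_{L^q(Y_n)}\big\rVert_{L^p(Y')},
\]
which is Minkowski's inequality for $p>0$ and H\"older's for $p=0$. Apply the hypothesis to $Y_n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dich}]
Write $\theta=6\delta$. We work on a torus $\HH/N\cL$, with i.i.d.\ $\varphi_b$ of law $\mu$. Constants depend on $K,\mu,\theta$, but not on $N$.

There are two \emph{colors} of edges. The primal edges are the open edges of $\HH$. The dual edges are the edges of the dual lattice that cross closed edges. Once a color is chosen, $\omega_e$ indicates that $e$ (or its dual) has this color, and ``increasing'' refers to $\omega$. For $0\le r\le3\delta$, let $\sP_r$ be the random-cluster measure of the torus with the field
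\[
\varphi+3\delta-r\quad\text{(primal color)},\qquad\qquad\varphi+3\delta+r\quad\text{(dual color)}.
\]
In both cases, increasing $r$ favors the chosen color, and the FKG, monotonicity and finite energy properties hold. Let $\PP_r=\EE\,\sP_r$, which is invariant under the lattice symmetries. The measure $\PP_0$ does not depend on the color.

We will show that, at each large scale, one of the two colors forms a circuit with overwhelming probability at $r=3\delta$.

\begin{enumerate}[wide]
\item \emph{Derivatives.} Let $\mathcal E_b$ be the set of edges with an endpoint in the block $b$. For increasing $f$, set
\[
\Delta_b(f)=\sP(f\mid\omega=1\text{ on }\mathcal E_b)-\sP(f\mid\omega=0\text{ on }\mathcal E_b).
\]
This quantity does not depend on $\varphi_b$. Let $\partial_b$ be the derivative in $\varphi_b$, with the sign that favors the chosen color. Then $\partial_b\sP(f)=\sum_{e\in\mathcal E_b}\kappa_{e,b}\Cov(f,\omega_e)$, with $c\le\kappa_{e,b}\le C$. We claim that
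\begin{equation}\label{eq:der}
0\le\Cov(f,\omega_e)\le\Delta_b(f)\quad(e\in\mathcal E_b),\qquad c\,\Delta_b(f)\le\partial_b\sP(f)\le C\Delta_b(f).
\end{equation}
The first inequalities and the upper bound follow by conditioning $f$ on $\omega|_{\mathcal E_b}$. For the lower bound, note that $\sum_{e\in\mathcal E_b}\omega_e-\prod_{e\in\mathcal E_b}\omega_e$ is increasing. By FKG and finite energy,
\[
\sum_{e\in\mathcal E_b}\Cov(f,\omega_e)\ge\Cov\Big(f,\prod_{e\in\mathcal E_b}\omega_e\Big)
\ge\sP(\omega=1\text{ on }\mathcal E_b)\,\sP(\omega=0\text{ on }\mathcal E_b)\,\Delta_b(f)\ge c\Delta_b(f).
\]

\item \emph{An influence inequality.} Let $f$ be increasing with values in $[0,1]$, and let $I_b(f)=\EE\Delta_b(f)$. We claim that
\begin{equation}\label{eq:infl}
\Var_{\PP_r}(f)\le C\,\frac{\sum_bI_b(f)}{\log(e/\max_bI_b(f))}.
\end{equation}
Talagrand's inequality \cite[Theorem 1.5]{Tal} states that, on a discrete cube with the uniform measure,
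\[
\Var F\le C\sum_j\frac{\norm{D_jF}_2^2}{\log(e\norm{D_jF}_2/\norm{D_jF}_1)},
\]
where $D_jF$ is the change of $F$ when the $j$th bit is flipped. If $|D_jF|\le1$, then $\norm{D_jF}_2^2\le\norm{D_jF}_1$, and the $j$th term is at most $2\norm{D_jF}_1/\log(e/\norm{D_jF}_1)$.

Now let $F$ be an increasing $[0,1]$-valued function of independent uniform variables $U_i$. Put $J_i=\EE(F|_{U_i=1}-F|_{U_i=0})$. Flipping the $k$th binary digit of $U_i$ changes $F$ by at most $2^{1-k}J_i$ in $L^1$. Condition on finitely many digits and pass to the limit, as in \cite{BKKKL}. This gives
\[
\Var F\le C\sum_iJ_i\big/\log(e/\max_iJ_i).
\]

We represent $f$ in this form. Each $\varphi_b$ is a monotone function of one uniform variable. Given $\varphi$, we sample the edges $e_1,e_2,\dots$ in turn, as in \cite{GG}:
\[
\omega_{e_i}=\mathbf 1\{U_i>\sP(\omega_{e_i}=0\mid\mathcal F_{i-1})\},\qquad\mathcal F_{i-1}=\sigma(\omega_{e_1},\dots,\omega_{e_{i-1}}).
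\]
With the appropriate orientation of the block variables, $f$ is increasing in all variables. The variable of a block $b$ has $J\le I_b(f)$. For an edge $e_i\in\mathcal E_b$, finite energy gives
\[
J_i\le C\,\EE\,\sP\big(\Cov(f,\omega_{e_i}\mid\mathcal F_{i-1})\big)\le C\,\EE\Cov(f,\omega_{e_i})\le CI_b(f).
\]
The middle inequality holds because $\sP(f\mid\mathcal F_{i-1})$ and $\sP(\omega_{e_i}\mid\mathcal F_{i-1})$ are increasing, and thus positively correlated. This proves \eqref{eq:infl}.

\item \emph{A differential inequality.} We use translations to make the influences small; compare \cite{DRT}. Let $2\le\ell<N/2$. Suppose that $A^-,A,A^+$ are increasing events with $A^-\subset A+u\subset A^+$ for all $u\in\cL$ with $|u|\le\ell$. Then
\begin{equation}\label{eq:diff}
\frac d{dr}\PP_r(A)\ge c_1\log\ell\ \,\PP_r(A^-)\big(1-\PP_r(A^+)\big).
\end{equation}
Indeed, let $f$ be the average of the indicators of these translates, and let $\Sigma=\sum_bI_b(\mathbf 1_A)$. Translation invariance gives $\sum_bI_b(f)=\Sigma$ and $I_b(f)\le\Sigma/\ell^2$. Since $f=1$ on $A^-$ and $f=0$ outside $A^+$, its variance is at least $\PP_r(A^-)(1-\PP_r(A^+))$. The left side of \eqref{eq:diff} is at least $c\Sigma$ by \eqref{eq:der}. If $\Sigma\ge\ell$, we are done. Otherwise, apply \eqref{eq:infl}.

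From now on, $n$ is large and
\[
\eps=\min\big(\tfrac14,\tfrac{c_1\delta}{30}\big),\quad h=\lceil n^{1-\eps}\rceil,\quad\ell=\lfloor\sqrt n\rfloor,\quad M=\lfloor n^\eps\rfloor,\quad R=20nM,\quad N=10R .
\]

\item \emph{Every long path has an elongated piece.} For a self-avoiding path $\gamma$ in $\HH$ or in its dual, let $w_j(\gamma)$ be the oscillation of $\xi_j$ on $\gamma$, and let $w=\max_jw_j$. Call $\gamma$ \emph{elongated} if $w(\gamma)-\min_jw_j(\gamma)\ge8h$. We claim that every $\gamma\subset\{|\cdot|\le3n\}$ with $w(\gamma)\ge n/2$ has an elongated subpath. The counting argument below is inspired by \cite{BR}.

Suppose not. Let $\gamma^0$ be any subpath, and let $w_0=w(\gamma^0)$. Given $\gamma^k\subset\gamma^0$, let $d$ be the difference of its endpoints. The three numbers $\xi_j(d)$ add up to zero and have modulus at most $w_0$. Hence $|\xi_j(d)|\le w_0/2$ for some $j$. Let $\gamma^{k+1}$ be the part of $\gamma^k$ between a minimum and a maximum of this $\xi_j$. Since $\gamma^k$ is not elongated,
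\[
w_j(\gamma^{k+1})=w_j(\gamma^k)\ge w(\gamma^k)-8h,\qquad\text{and hence}\qquad w_j(\gamma^{k+1})\ge w_0-8h(k+1).
\]
As long as $8h(k+1)\le w_0/4$, the endpoints of $\gamma^{k+1}$ differ in $\xi_j$ by at least $3w_0/4$. Those of $\gamma^k$ differ by at most $w_0/2$. One of the two pieces removed from $\gamma^k$ therefore has $w\ge w_0/8$. Thus $\gamma^0$ contains $\lfloor w_0/32h\rfloor$ edge-disjoint subpaths with $w\ge w_0/8$.

Starting from $\gamma$, repeat this construction $\lceil6/\eps\rceil$ times. For large $n$, each round multiplies the number of subpaths by at least $n^{\eps/2}$. We obtain $n^3$ edge-disjoint nontrivial subpaths in a region with $O(n^2)$ edges. This is a contradiction.

\item \emph{Crossings become likely.} Rectangles refer to the coordinates $(\xi_1,\xi_2)$. Let $\cC(k',k)$ be the event that a curve contained in the edges of the chosen color crosses $[0,k']\times[0,k]$ from left to right.

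By planar duality, either a primal path joins $\Lambda_n$ to $\partial\Lambda_{2n}$, or a dual circuit surrounds $\Lambda_n$ within $\{|\cdot|\le3n\}$. By Step 4, every configuration thus contains an elongated path of one color in this region. After a permutation of the $\xi_j$, it has $w_1\ge w_2+8h$. It then crosses a rectangle of size $(k+5h)\times k$ with corners in $h\mathbb Z^2$ and $h\le k\le7n$. There are $O((n/h)^3)$ possibilities. By symmetry, for some color and some $k$,
\[
\PP_0\big(\cC(k+5h,k)\big)\ge cn^{-3\eps}.
\]
We fix this color and this $k$.

For $0\le j\le h/\ell$, let $p_j(r)$ be the $\PP_r$-probability of a left-right crossing of
\[
[j\ell,\,k+5h-j\ell]\times[-j\ell,\,k+j\ell].
\]
It is nondecreasing in $j$ and in $r$, and \eqref{eq:diff} gives $p_{j+1}'\ge c_1\log\ell\ p_j(1-p_{j+2})$. Put $p=p_j(r)$ and $q=p_{j+2}(r+1/(c_1\log\ell))$. Integration yields $q-p\ge p(1-q)$, that is,
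\[
\frac q{1-q}\ge2\,\frac p{1-p}.
\]
We can repeat this $\lfloor c_1\delta\log\ell\rfloor$ times while keeping $r\le\delta$ and $j\le h/\ell$. The odds are multiplied by at least $n^{7\eps}$. With $k'=k+2h\le8n$, we conclude that
\begin{equation}\label{eq:cross}
\PP_\delta\big(\cC(k'+h,k')\big)\ge1-Cn^{-4\eps}.
\end{equation}

\item \emph{Many circuits.} Two translates of the rectangle in \eqref{eq:cross}, shifted horizontally by $h$, overlap in a square. A vertical crossing of that square joins their horizontal crossings. Such a vertical crossing is provided by the image of \eqref{eq:cross} under $\xi_1\leftrightarrow\xi_2$. Therefore $O(R/h)$ copies of the event in \eqref{eq:cross} produce a circuit around the origin in any one of the annuli
\[
\{10ni\le|\cdot|\le10ni+k'\},\qquad1\le i\le M .
\]
In total, $O(MR/h)=O(n^{3\eps})$ copies are needed. By a union bound, they all occur with probability $1-o(1)$.

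Let $\mathsf N$ be the maximal number of edge-disjoint circuits of the chosen color that surround the origin within $\{2\le|\cdot|\le R-2\}$. We have shown that $\EE\,\sP_\delta(\mathsf N)\ge M/2$.

\item \emph{The absence of circuits is very unlikely.} Let $B=\{\mathsf N=0\}$, a decreasing event, and let $|\omega|=\sum_e\omega_e$. As in \cite{GP}, the function $|\omega|-\mathsf N$ is increasing. By FKG,
\[
\frac d{dr}\sP_r(B)\le c\Cov(\mathbf 1_B,|\omega|)\le c\Cov(\mathbf 1_B,\mathsf N)=-c\,\sP_r(B)\,\sP_r(\mathsf N).
\]
Integrating from $\delta$ to $2\delta$ gives $\EE\log\sP_{2\delta}(B)\le-cM$.

It remains to rule out atypical environments. Regard $F=\sP(B)$ as a function of one variable $\varphi_b$. Let $F_0=\sP(B\mid\omega=0\text{ on }\mathcal E_b)$ and $d=\Delta_b(1-\mathbf 1_B)/F_0\le1$. Neither depends on $\varphi_b$. By finite energy, $cF_0\le F\le F_0$. Hence \eqref{eq:der} gives
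\[
cd\le-\partial_b\log F\le Cd .
\]
A further shift of $\varphi_b$ by $\delta$ thus lowers $\log F$ by at least $c\delta d$, while the oscillation of $\log F$ is at most $Cd$. By Hoeffding's lemma, with norms taken in the single variable $\varphi_b$,
\[
\log\norm{F_{\rm shifted}}_q\le\log\norm F_0-c\delta d+Cqd^2\le\log\norm F_0
\]
for a fixed small $q\in(0,1)$. Lemma~\ref{lem:tensor} with $p=0$ and $A=1$ now yields
\begin{equation}\label{eq:B}
\PP_{3\delta}(B)\le\EE\,\sP_{3\delta}(B)^q\le\exp\big(q\,\EE\log\sP_{2\delta}(B)\big)\le e^{-cM}.
\end{equation}
This is smaller than any power of $1/R$ as $n\to\infty$.

\item \emph{Conclusion.} One of the two colors is selected in Step 5 for infinitely many $n$. Let $x\in\Lambda_0$ and $u\in\partial\Lambda_R$.

Suppose that it is the dual color. Then \eqref{eq:B} concerns the field $\varphi+\theta$. The event $x\leftrightarrow u$ implies $B$, and the free measure on $\Lambda_R$ is dominated by the measure on the torus. Hence $\pi_R\le CRe^{-cM}$, and the law of $\varphi_b+\theta$ is subcritical.

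Suppose that it is the primal color. Then \eqref{eq:B} concerns the field $\varphi$. Let $D=\Lambda_{2R+1}$, and redefine $\varphi=\sqrt3/2$ on the connected ring $D\setminus\Lambda_{2R}$. The edges of the ring have $t_e=1$ and are open almost surely. Thus $\sP_D$ dominates the wired measure, and hence the torus measure, on the edges of $\Lambda_{2R}$. By \eqref{eq:dual},
\[
\EE\norm{G_D(x,u)}\le C\,\EE\,\sP_D(B)\le Ce^{-cM}.
\]
Finally, \eqref{eq:domain} with $S=\Lambda_R$ gives $\tau_R\le CR^2e^{-cM}$ for the law $\mu$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
The quantity $\tau_L$ is continuous in $(m,\lambda)$, so the hypothesis holds in a neighborhood. All constants below are uniform on a small enough neighborhood.
\begin{enumerate}[wide]
\item \emph{Exponential decay at zero energy.} Let $D=\Lambda_R$ and $S=\Lambda_L(x)$, with $S\cup\partial S\subset D\setminus\{y\}$. The resolvent identity gives
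\[
\norm{G_D(x,y)}\le3\sum_{u\in\partial S}\norm{G_S(x,u)}\ \max_{v\in\partial S}\norm{G_D(v,y)} .
\]
By \eqref{eq:domain}, the maximum is at most $C\sum_{v\in\partial S}\norm{G_{D\setminus S}(v,y)}$, which is independent of $G_S$. By \eqref{eq:domain} again, this sum is at most $CL\sum_{v\in\partial S}\norm{G_D(v,y)}$. Therefore
\[
\EE\norm{G_D(x,y)}\le C_0L^2\tau_L\max_{v\in\partial S}\EE\norm{G_D(v,y)},\qquad C_0=C_0(K).
\]
Take $c_0=1/(2C_0)$. Iterating from $x\in\Lambda_0$ and ending with \eqref{eq:primal}, we obtain $\tau_R\le Ce^{-c_2R}$ for all $R$ and some $c_2>0$.

\item \emph{A reverse H\"older inequality.} Let $g$ be an entry of $G(z;u,y)$, with $\operatorname{Im}z\neq0$. Changing $\varphi_b$ is a perturbation of rank $2K^2$. Hence $g$ is a ratio of two polynomials of degree at most $2K^2$ in $\varphi_b$.

Let $\EE_b$ be the expectation in $\varphi_b$. Unless $g$ vanishes identically, $Y=\log|g|-\EE_b\log|g|$ is a signed sum of at most $4K^2$ terms
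\[
Y_a=\log|\varphi_b-a|-\EE_b\log|\varphi_b-a|,\qquad a\in\mathbb C .
\]
Since $\varphi_b$ is bounded and has a bounded density, $\sup_a\EE_be^{|Y_a|/2}<\infty$. Hence $\EE_be^{c|Y|}\le C$. For small $s$, we get $\EE_be^{2sY}\le1+Cs^2$ and $\EE_be^{sY}\ge1$. This means that $\norm g_{2s}\le e^{Cs}\norm g_s$ in the variable $\varphi_b$.

Let $\EE_S$ be the expectation over the blocks of $S=\Lambda_R(x)$. Lemma~\ref{lem:tensor} with $\delta=0$ gives
\begin{equation}\label{eq:RH}
\big(\EE_S|g|^{2s}\big)^{1/2}\le e^{Cs^2R^2}\,\EE_S|g|^s .
\end{equation}

\item \emph{Fractional moments.} Take $R$ large, $s=R^{-2/3}$ and $E_0=e^{-c_2R}$. Let $|z|\le4E_0$ with $\operatorname{Im}z\ne0$. By \eqref{eq:primal}, $\norm{G_S}\le CR^2$, and so $\norm{G_S(z)-G_S}\le CR^4E_0$. Put
\[
\mathcal X=\sum_{u\in\partial S}\norm{G_S(z;x,u)} .
\]
Then $\mathcal X\le CR$ in every configuration. By Step 1, $\mathcal X\le e^{-c_2R/2}$ outside an event of probability at most $e^{-c_2R/3}$ that depends only on the blocks of $S$. On that event, use the Cauchy--Schwarz inequality and \eqref{eq:RH}. This gives
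\[
\EE\big[\mathcal X^s|g|^s\big]\le\big(e^{-c_2sR/2}+Ce^{Cs^2R^2-c_2R/6}\big)\EE|g|^s\le e^{-c_2R^{1/3}/3}\,\EE|g|^s .
\]
The resolvent identity gives
\[
\norm{G(z;x,y)}\le C\mathbf 1_{y\in S}+3\mathcal X\max_{u\in\partial S}\norm{G(z;u,y)}.
\]
Raise it to the power $s$, and bound the maximum by the sum over the $O(R)$ matrix entries involved. For $R$ large enough, $F(x)=\EE\norm{G(z;x,y)}^s$ satisfies
\[
F(x)\le C\mathbf 1_{y\in\Lambda_R(x)}+\tfrac12\max_{u\in\partial\Lambda_R(x)}F(u).
\]
Since $F\le|\operatorname{Im}z|^{-s}$ is bounded, we get $\sup F\le2C$, and then exponential decay by iteration. This proves \eqref{eq:AM} for $|\eta|\le2E_0$. For larger $|\eta|$, it follows from the Combes--Thomas estimate \cite{AW}.

Using $\norm{G(E+i\eta)}\le|\eta|^{-1}$, we deduce, for some $c_3>0$,
\begin{equation}\label{eq:first}
\EE\norm{G(E+i\eta;x,y)}\le C|\eta|^{s-1}e^{-c_3|x-y|},\qquad |E|\le2E_0,\quad\eta\neq0 .
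\end{equation}

\item \emph{Dynamical localization.} Let $I=[-E_0,E_0]$ and $\nu_x(\cdot)=\tr\mathbf 1_{(\cdot)}(H)(x,x)$. For every Borel set $A$ and every $f$ as in \eqref{eq:DL},
\begin{equation}\label{eq:split}
\norm{f(H)(x,y)}\le\nu_x(I\setminus A)^{1/2}+\nu_y(I\cap A)^{1/2}.
\end{equation}
We may assume that $r=\lfloor|x-y|/4\rfloor$ is large. The boxes $\Lambda_r(x)$ and $\Lambda_r(y)$ are then disjoint. Set $\eta=e^{-c_3r/4}$ and $\kappa=\eta^{1/4}$.

Let $\rho_x(E)=\operatorname{Im}\tr G(E+i\eta;x,x)$, and define $\tilde\rho_x$ in the same way from $H_{\Lambda_r(x)}$. The resolvent identity and \eqref{eq:first} give
\[
\EE|\rho_x-\tilde\rho_x|\le Cr\eta^{-2}e^{-c_3r}\le C\eta\qquad\text{on }2I,
\]
and likewise at $y$. The $\nu_x$-measure of a Borel set is at most the integral of $\rho_x$ over its $\eta$-neighborhood.

Let $A_a$ be the $a$-neighborhood of the spectrum of $H_{\Lambda_r(x)}$, and take $A=A_{2\kappa}$. Outside $A_\kappa$ we have $\tilde\rho_x\le2\eta/\kappa^2$. Therefore
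\[
\EE\,\nu_x(I\setminus A)\le\EE\int_{2I\setminus A_\kappa}\rho_x\,dE\le C\eta^{1/2}.
\]
Since $\tilde\rho_y$ is independent of $A_{3\kappa}$, we also have
\[
\EE\,\nu_y(I\cap A)\le C\eta+\EE\int_{2I\cap A_{3\kappa}}(\EE\rho_y)(E)\,dE .
\]
The domain of integration is a union of $O(r^2)$ intervals of length at most $6\kappa$. If $J$ is such an interval, with center $E_J$, the spectral theorem gives $\int_J\rho_y\le C\kappa\norm{G(E_J+i\kappa;y,y)}$. Hence $\int_J\EE\rho_y\le C\kappa^s$ by \eqref{eq:first}, and $\EE\,\nu_y(I\cap A)\le Cr^2\kappa^s$. Inserting these bounds in \eqref{eq:split} proves \eqref{eq:DL}.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
\begin{enumerate}[wide]
\item \emph{The clean operator.} Let $\varphi=\frac32+m>0$ be constant. Let $e_1,e_2,e_3$ be the edge vectors at a vertex, and put
\[
A_\pm(k)=\sum_je^{\pm ik\cdot e_j}\Pi_{\pm e_j},\qquad f(k)=\sum_je^{ik\cdot e_j},\qquad\Phi=|f|^2/9\in[0,1].
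\]
Since $\tr(\Pi_{e_j}\Pi_{-e_l})=\frac34$ for $j\ne l$, we have $\tr(A_+A_-)=\frac34(|f|^2-3)$ and $\det A_+\det A_-=\frac9{16}|f|^2$. By \eqref{eq:wilson}, the determinant of the Bloch Hamiltonian is
\[
\det(\varphi^2-A_+A_-)=\Phi\big(\varphi^2-\tfrac94\big)^2+(1-\Phi)\big(\varphi^4+\tfrac94\varphi^2\big).
\]
It vanishes only at $m=0$ and $k=0$. There the kernel consists of the constant spinors. On this two-dimensional space, the Bloch Hamiltonian is $m\sigma_3+\frac34k\cdot\sigma$ to first order.

Thus $H$ has a spectral gap for $m\ne0$. For $m>0$ we have $\Ch=0$, because $H/m\to\sigma_3$ as $m\to\infty$. A single nondegenerate conical crossing changes the Chern number by $\pm1$ \cite{Bel,Dro}. Hence $|\Ch|=1$ for $-\frac32<m<0$.

At $m=0$, a constant spinor solves $H\psi=0$. Expressing $\psi(x)$ through its values on $\partial\Lambda_L$ gives $\tau_L\ge\frac13$. So the point mass at $\frac32$ is not subcritical. By Proposition~\ref{prop:dich}, every point mass at $\varphi>\frac32$ is subcritical.

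\item \emph{The critical mass.} Let $\mu_{m,\lambda}$ be the law of $\varphi_b$, and define
\[
m_c(\lambda)=\inf\{m>\lambda-m_*:\ \mu_{m,\lambda}\text{ is subcritical}\}.
\]
Step 1 and monotonicity give $-v_+\lambda\le m_c(\lambda)\le\lambda$.

If $m>m_c$, then $\mu_{m,\lambda}$ is subcritical, so that $\liminf L^2\tau_L=0$. If $m<m_c$, then $\mu_{m+\theta,\lambda}$ is not subcritical for small $\theta>0$, and Proposition~\ref{prop:dich} again gives $\liminf L^2\tau_L=0$. In both cases, Proposition~\ref{prop:crit} provides a mobility gap.

\item \emph{Local constancy of the Chern number.} Suppose that Proposition~\ref{prop:crit} applies at $(m,\lambda)$. By \eqref{eq:first}, $\EE\,\nu_x(\{0\})\le C\eta^s$ for all $\eta>0$. So $0$ is almost surely not an eigenvalue. Write $P$ as a contour integral that crosses the real axis at $0$ and below the spectrum, as in \cite{AG}. Then \eqref{eq:first} and the Combes--Thomas estimate give $\EE\norm{P(x,y)}\le Ce^{-c|x-y|}$, uniformly near $(m,\lambda)$.

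For fixed $V$, the operator $H$ is norm continuous in $(m,\lambda)$. Therefore $P$ is almost surely strongly continuous at $(m,\lambda)$. By dominated convergence, the integer $\Ch$ is continuous there, hence constant in a neighborhood. The same holds at $\lambda=0$, $m\neq0$, where there is a spectral gap.

\item \emph{The two phases.} For $m>m_c$, deform $V$ linearly to the constant $v_+$. The field $\varphi$ increases, so its law remains subcritical, and Step 3 applies along the whole path. The path ends at the constant mass $m+v_+\lambda>0$. Hence $\Ch=0$.

For $m<m_c$, deform $V$ linearly to the constant $-1$. The parameters remain admissible and $\varphi$ decreases. With $\theta$ as in Step 2, the law of $\varphi_b+\theta$ is therefore not subcritical anywhere along the path. By Proposition~\ref{prop:dich}, Step 3 applies again. The path ends at the constant mass $m-\lambda<0$. Hence $|\Ch|=1$. This proves (i) and (ii).

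\item \emph{The critical point.} Let $m=m_c$ be admissible. If $L^2\tau_L<c_0$ for some $L$, then $\Ch$ is constant near $m_c$ by Step 3. This contradicts (i) and (ii). So $\tau_L\ge c_0L^{-2}$ for all $L$.

Let $L$ be large and $\eta=L^{-8}$. By \eqref{eq:primal}, $\norm{G_{\Lambda_L}(i\eta)-G_{\Lambda_L}}\le CL^{-4}$. The matrices $G_{\Lambda_L}(i\eta;u,v)$ are therefore bounded, and the resolvent identity gives, for some $x\in\Lambda_0$,
\begin{equation}\label{eq:lower}
cL^{-2}\le\sum_{u\in\partial\Lambda_L}\EE\norm{G_{\Lambda_L}(i\eta;x,u)}\le CL\sum_{u\in\partial\Lambda_L}\EE\norm{G(i\eta;x,u)} .
\end{equation}
Now write
\[
G(i\eta)=i\int_0^\infty e^{-\eta t}e^{-itH}g(H)\,dt+(1-g(H))G(i\eta).
\]
The last term is a smooth function of $H$, with derivatives bounded uniformly in $\eta$. By polynomial approximation, its kernel decays faster than any power. If the supremum in (iii) were finite, the Cauchy--Schwarz inequality would bound the last sum in \eqref{eq:lower} by $C\eta^{-1}L^{1/2-12}=CL^{-7/2}$. This contradicts \eqref{eq:lower} for large $L$.\qedhere
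\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:TAI}]
The argument uses convexity in one variable at a time, as was done for random bonds in \cite{ACCN}.
\begin{enumerate}[wide]
\item \emph{A comparison principle.} Let $\mu,\mu'$ have compact support in $(\sqrt3/2,\infty)$, and suppose that
\begin{equation}\label{eq:order}
\int\frac{d\mu(\varphi)}{\varphi+s}\le\int\frac{d\mu'(\varphi)}{\varphi+s}\qquad\text{for all }s\in[0,s_*].
\end{equation}
We claim that $\mu$ is subcritical whenever $\mu'$ is.

By \eqref{eq:FK}, $\sP_D(x\leftrightarrow u)=Z(D)^{-1}\sum_{\odd(\zeta)=\{x,u\}}t^\zeta$. A vertex $v\notin\{x,u\}$ has degree $0$ or $2$ in each $\zeta$. So the numerator and the denominator are both affine in $a_v^2=\sqrt3/(2\varphi_v)$. Write $Z(D)=Z_0+a_v^2Z_1$, where $Z_0=Z(D\setminus v)$. There are at most three pairs of edges at $v$, and \eqref{eq:FK} on $D\setminus v$ gives $Z_1\le3Z_0$. Hence
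\[
\sP_D(x\leftrightarrow u)=\alpha+\frac{\alpha'}{\varphi_v+s},\qquad s=\frac{\sqrt3Z_1}{2Z_0}\in[0,s_*],
\]
where $\alpha,\alpha',s$ do not depend on $\varphi_v$. By monotonicity, $\alpha'\ge0$.

Replacing $\mu'$ by $\mu$ at such a vertex therefore cannot increase the expectation. We do this at one vertex after another. Changing $\varphi_x$ and $\varphi_u$ costs only a bounded factor, by finite energy. Thus $\pi_L(\mu)\le C\pi_L(\mu')$, which proves the claim.

\item \emph{The bounds.} For the law $\mu_{m,\lambda}$, set $\mathsf M_s=(\EE(\varphi_x+s)^{-1})^{-1}-s$. It is continuous and strictly increasing in $m$. By the Cauchy--Schwarz inequality, it is nondecreasing in $s$. It is smaller than $\frac32$ at $m=0$, by Jensen's inequality, and larger than $\frac32$ at $m=\lambda$. So $m^+$ and $m^-$, which solve $\mathsf M_0=\frac32$ and $\mathsf M_{s_*}=\frac32$, are well defined in $(0,\lambda)$.

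If $m>m^+$, then \eqref{eq:order} holds with $\mu=\mu_{m,\lambda}$ and with $\mu'$ the point mass at $\mathsf M_0>\frac32$. Hence $\mu_{m,\lambda}$ is subcritical. If $m\le m^-$, then \eqref{eq:order} holds with $\mu$ the point mass at $\frac32$ and $\mu'=\mu_{m,\lambda}$. Hence $\mu_{m,\lambda}$ is not subcritical. This gives $m^-\le m_c\le m^+$.

\item \emph{Monotonicity.} Let $0<\lambda<\lambda'<m_*$. Since $V\ge-1$, we have $m+(\lambda'-\lambda)+\lambda'V\ge m+\lambda V$. Therefore $m_c(\lambda')\le m_c(\lambda)+\lambda'-\lambda$.

For $a\ge\frac32$, the function $\lambda\mapsto\EE(a+\lambda V_x)^{-1}$ is strictly convex with zero derivative at $0$, hence strictly increasing. By compactness, there is $\theta>0$ such that \eqref{eq:order} holds with $\mu=\mu_{m,\lambda}$ and $\mu'=\mu_{m+\theta,\lambda'}$ for all $m\in[0,1]$. Taking $m$ just below $m_c(\lambda)$, we obtain $m_c(\lambda')\ge m_c(\lambda)+\theta$.

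Thus $m_c$ is strictly increasing and $1$-Lipschitz, and it tends to $0$ as $\lambda\to0$. The equation $m_c(\lambda)=m$ has exactly one solution $\lambda_c$ for each $m$ in the stated range. The remaining assertions follow from Theorem~\ref{thm:sharp} and, at $\lambda=0$, from the spectral gap of the clean operator.\qedhere
\end{enumerate}
\end{proof}

\end{document}
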